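# Three-Particle Reactions in One Dimension: The Density to All Orders

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the reactions $3A\to(\emptyset,A,2A)$ in one dimension, the renormalization group predicts a density of order $\sqrt{\ln t/t}$ with a universal first correction. We prove for the lattice process, at any finite reaction rate, that the density has a complete asymptotic expansion in powers of $1/\sqrt{\ln(t/\tau)}$. Every coefficient is universal, and the rate enters only through the time $\tau$, which we find exactly. We also calculate the third, two-loop term, and show that the field rescaling relations between mixed reactions hold to all orders.

## I. Introduction

The decay $kA\to\ell A$ of diffusing particles is governed by fluctuations at and below the dimension $d_c=2/(k-1)$. Three-particle reactions on a line are therefore marginal. Smoluchowski arguments [1,2] and Lee's renormalization group (RG) calculation [3] give a logarithmic correction to the rate equation, and the RG has also been applied to the multi-particle probabilities [4]. Vollmayr-Lee and Gildner [5] added a universal one-loop term, obtaining

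$$\sqrt{Dt}\,n(t)=A\sqrt{\ln t}+B+O(1/\sqrt{\ln t}).\tag{1}$$

They argued that the loop expansion continues in powers of $1/\sqrt{\ln(t/\tau)}$, and attributed the remaining gap to their simulations to the next term. They did not determine that term or $\tau$, and their perturbative argument does not bound the remainder.

Rigorous leading asymptotics are known for pair reactions [6,7], including multi-point functions in $d_c=2$ [8], and for threshold reactions in high dimension [9]. Here we prove the entire series for three-particle reactions at $d_c=1$.

The model is as follows. Particles hop to each neighboring site of $\mathbb Z$ at rate $D$. A site with $\eta$ particles reacts at rate $\lambda\eta(\eta-1)(\eta-2)$, where $0<\lambda<\infty$, and three particles are then replaced by $\ell\in\{0,1,2\}$ with probability $q_\ell$. The initial state is Poisson with density $n_0>0$. Define

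$$c_1=\sum_\ell q_\ell(3-\ell),\qquad c_2=\tfrac12\sum_\ell q_\ell(3-\ell)(2+\ell),\qquad A=\Big(\frac{\sqrt3}{4\pi c_1}\Big)^{1/2},$$

$$L=\ln\frac t\tau=\ln(72Dt)+\gamma_E+\frac{2\pi D}{\sqrt3\,\lambda},\qquad \xi=\frac{c_2}{c_1A\sqrt L},\tag{2}$$

where $\gamma_E$ is Euler's constant.

**Main result.** *There are numbers $f_{jk}$, independent of $D,\lambda,n_0$ and the $q_\ell$, such that for every $N$, as $t\to\infty$,*

$$n(t)=A\sqrt{\frac{L}{Dt}}\,\Big[\sum_{j+2k<N}f_{jk}\,\xi^jL^{-k}+O(L^{-N/2})\Big].\tag{3}$$

*The first are $f_{00}=1$, $f_{10}=9\sqrt{2\pi}/64$, and*

$$f_{01}=\frac{4\pi^2}{9}-\frac{3\sqrt3\,\pi}{4}-\frac{115}{24},\qquad f_{20}=\frac{81\pi}{4096}\Big(\frac{31}3-16\ln2\Big)-\frac32\,\mathcal I,\tag{4}$$

*where $\mathcal I$ is the convergent, parameter-free integral (28).*

The terms $f_{00}$ and $f_{10}$ reproduce eq. (1). Going one order further,

$$\sqrt{Dt}\,n(t)=A\sqrt{\ln t}+\frac{f_{10}c_2}{c_1}+\frac{A\,(f_{01}-\frac12\ln\tau)+f_{20}\,c_2^2/(c_1^2A)}{\sqrt{\ln t}}+O\Big(\frac1{\ln t}\Big).\tag{5}$$

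Equation (3) also shows that $\ln\ln t$ never appears, and that the coefficient of $1/\ln t$ in eq. (5) is again free of $\tau$. Finally, two reactions with equal $c_2/\sqrt{c_1}$, $D$ and $\lambda$ have the same $\sqrt{c_1}\,n(t)$ to all orders. This is the field rescaling relation proposed in [5].

Sections II and III derive the moment hierarchy, upper bounds, and a contact relation that replaces coupling renormalization. Section IV shows that the coarse-grained density concentrates. The expansion is proved in Sec. V and its first coefficients are calculated in Sec. VI.

Several ideas are borrowed. Replacing the reaction term by a smoothed product with an effective rate goes back to [7,10], and our centered moments are the $v$-functions of [11]. The cell argument of Sec. III A resembles the one used for the dilute Bose gas [12], and the notation $\prec$ is adapted from [13]. We use without proof only standard martingale inequalities and heat kernel estimates for the simple random walk.

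## II. Moment Hierarchy

### A. Construction

Set $D=1$. Give each initial particle an independent random walk, continued after its death, and give each triple a Poisson clock of rate $6\lambda$. A *hit* is a tick of that clock while the three walks share a site. If all three particles are alive, the hit is a reaction, and the survivors are chosen uniformly.

In any finite time infinitely many bonds are crossed by no walk, so the process is well defined. It is dominated by the free Poisson system. Particles that are still alive can have had no hit among themselves.

Let $\mu_t$ be the counting measure of the living particles and $\mathcal F_t$ the history. Let $\rho_m(t;x)$ be the expected number of ordered $m$-tuples of distinct particles at $x=(x_1,\dots,x_m)$, and put $\Gamma_m(t;y,x)=\lambda\rho_{m+3}(t;y,y,y,x)$. A reaction destroys on average $j!\,c_j$ of the ordered $j$-tuples of its participants, where $c_3=1$. Hence

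$$(\partial_t-\Delta)\rho_m=-\sum_{j=1}^3j!\,c_j\sum_{|I|=j}\delta_I\,\Gamma_{m-j}(x_I,x_{I^c}).\tag{6}$$

Here $\delta_I$ forces the $x_i$ with $i\in I$ to a common value $x_I$. Every term on the right is nonpositive, so discarding terms gives upper bounds. We write $p_\sigma$ for the kernel of one walk and $P_\sigma$ for free evolution in any number of variables.

### B. Three walks

Let $Q_\sigma(x)=\sum_z\prod_{i=1}^3p_\sigma(z-x_i)$, and let $Q_\sigma=Q_\sigma(0,0,0)=(4\pi\sqrt3\,\sigma)^{-1}+O(\sigma^{-2})$. Fourier transformation gives, as $z\to0$,

$$\int_0^\infty e^{-z\sigma}Q_\sigma\,d\sigma=\frac1\pi\int_0^\pi\frac{dp}{\sqrt{(z+6-2\cos p)^2-16\cos^2(p/2)}}=\frac{\ln(72/z)}{4\pi\sqrt3}+o(1).$$

Indeed, for $\sqrt z\ll\delta\ll1$ the ranges $p<\delta$ and $p>\delta$ supply the logarithms $\ln(6\delta^2/z)$ and $\ln(12/\delta^2)$. It follows that the effective coupling obeys

$$\frac1{g(\sigma)}\equiv\frac1\lambda+6\int_0^\sigma Q_{\sigma'}d\sigma'=\frac{\sqrt3}{2\pi}\ln\frac\sigma\tau+O(1/\sigma),\tag{7}$$

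with $\tau$ as in eq. (2).

Let $\Pi(\sigma)$ be the probability that three walks started together have no hit up to time $\sigma$. Decomposing at the last hit gives $1=\Pi(\sigma)+6\lambda\int_0^\sigma Q_{\sigma'}\Pi(\sigma-\sigma')d\sigma'$. Since $\Pi$ decreases,

$$\lambda\Pi(\sigma)\le g(\sigma).\tag{8}$$

Decomposing the expected number of hits at the first one gives, for any starting points $x$,

$$6g(\sigma)\int_0^\sigma Q_{\sigma'}(x)d\sigma'\le\mathbb P_x(\text{hit by time }\sigma)\le6g(\sigma)\int_0^{2\sigma}Q_{\sigma'}(x)d\sigma'.\tag{9}$$

## III. Upper Bounds and the Contact Relation

### A. Density bound

For large $T$ and $0\le s\le T$ we claim

$$\rho_k(s)\le C_k\Big(\frac{\ln T}{1+s}\Big)^{k/2}.\tag{10}$$

The proof applies equally on any ring much longer than $\sqrt T$.

Let $m=\lceil M\sqrt{\ln T}\rceil$ and $m^2\le s\le T$, and let $I$ be an interval of length at most $\sqrt{2s}$. We first show that, for any $\beta$, a large enough $M$ gives

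$$\mathbb P(m\text{ walks have no hit in time }s\text{ and all end in }I)\le e^{-\beta m},\tag{11}$$

whatever the starting points.

Divide the $\Lambda\sqrt s$-neighborhood of $I$ into at most $m/8$ cells of length $l\asymp\Lambda\sqrt s/m$. Divide time into $\asymp m^2/\Lambda^2$ steps of length $l^2$. Suppose some step begins with more than half of the walks outside the neighborhood. Chebyshev's inequality, applied at the first such step, bounds the probability that they end in $I$ by $(C/\Lambda)^m$.

Otherwise every step begins with at least $m/12$ disjoint triples, each within one cell. By eq. (9) they are hit independently, each with probability at least $c/\ln T$. All hits are then avoided with probability at most $\exp(-cM^2m/\Lambda^2)$. Choosing $\Lambda$ and then $M$ proves eq. (11).

Now let $X(s)$ be the supremum of the $L^m$ norm of $\mu_s(I)$ over intervals of length $\sqrt s$. Take the geometric mean of eq. (11) and the free probability that all the walks end in $I$. By Minkowski's inequality, the $m$th factorial moment of $\mu_{2s}(I)$ is at most $(Ce^{-\beta/2}X(s))^m$. For large $\beta$ this gives

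$$X(2s)\le2m+X(s)/2.$$

Poisson domination gives $X(s)\le Cm$ for $s\le2m^2$, so this bound holds up to $T$. Equation (10) follows from $\rho_k(2s;x)\le\mathbb E\prod_iP_s\mu_s(x_i)$, and from Poisson domination when $s\le2$.

### B. Scaled units

From now on we measure time in units of $T$ and length in units of $\sqrt T$. Integrals over space are lattice Riemann sums, $\rho_m$ and $p_\sigma$ are densities, and eq. (6) keeps its form. Put

$$L=\ln(T/\tau),\qquad\epsilon=L^{-1/2},\qquad g=\frac{2\pi\epsilon^2}{\sqrt3},\qquad\bar n_t=\frac{A}{\epsilon\sqrt t},$$

so that $c_1g\bar n_t^2=1/2t$.

Unless stated otherwise, times lie in a window $[\epsilon^C,\epsilon^{-C}]$ with $C$ fixed but arbitrary. Replacing $T$ by $tT$ changes $L$ by only $O(\ln\epsilon^{-1})$. Estimates proved near $t=1$ therefore hold, after scaling, throughout the window.

A quantity is *negligible* if it is $O(\epsilon^N)$ for all $N$. An event holds *with high probability* (whp) if its complement has negligible probability. We write $X\prec Y$, or $X=O_\prec(Y)$, if $\|X\|_p\le C_{p,\delta}\,\epsilon^{-\delta}Y$ for all $p<\infty$ and $\delta>0$.

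Equation (10) implies, for $\varphi\ge0$,

$$\|\mu_t(\varphi)\|_p\le C_p\Big(\bar n_t\int\varphi+\sup\varphi\Big).\tag{12}$$

It also implies

$$\rho_m\le C\bar n^m,\qquad\Gamma_m\le Cg\bar n^{m+3}.\tag{13}$$

For the second bound, keep in eq. (6) only the term that kills the triple at $y$. Apply the Feynman–Kac formula over a time $t/2$ and use eq. (8).

If the moments are conditioned on $\mathcal F_s$ with $s\le(1-\epsilon)t$, eq. (13) still holds in every $L^p$. We may take $s\ge t/2$. The conditional $\rho_m$ is then at most $\prod_iP_{t-s}\mu_s(x_i)$, which eq. (12) controls. For $\Gamma_m$, use eq. (8) on the second half of $[s,t]$.

### C. Number of reactions

Let $X$ be the number of reactions in a cell of length $\sqrt\vartheta$ and duration $\vartheta$ at times $t\in[1,3]$, where $\epsilon^{2/3}\le\vartheta\le1$. Then

$$X\prec\vartheta^{3/2}/\epsilon.\tag{14}$$

To prove this, condition on $\mathcal F_{1/2}$. Each reaction is the first hit of its triple. Let $Z$ be the conditional expected number of triples, alive at time $1/2$, whose first hit falls in the cell. By time reversal, the argument for $\Gamma_0$ gives $\|Z\|_p\le C\vartheta^{3/2}/\epsilon$.

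Disjoint triples are independent. The largest number $Y$ of disjoint reacting triples therefore has conditional factorial moments at most $Z^p$, so $Y\prec\vartheta^{3/2}/\epsilon$.

Each reaction kills each participant with probability at least $1/3$. The number $k_i$ of reactions of particle $i$ in the cell thus satisfies $\sum_i\mathbb Ek_i^p\le C_p\mathbb EX\le C_p/\epsilon$ for every $p$, and $\max k_i\prec1$. Equation (14) follows from $X\le3Y\max k_i$.

### D. Contact relation

Let $F(t,y,x)$ be supported in $r\le t\le1/r$, where $\epsilon^C\le r\le1/2$. Put

$$\|F\|_*=\sup\,(1+|y|+|x|)^{m+2}(|F|+|\nabla_{t,y,x}F|).$$

Angle brackets denote integration over time and space. For $\epsilon^C\le h\le\epsilon^{1/2}$,

$$\Big|\Big\langle F,\ (1+\epsilon^2\ln ht)\frac{\Gamma_m}{g}-(P_{ht}\rho_{m+3})(t;y,y,y,x)\Big\rangle\Big|\le\frac{C\sqrt h\,\|F\|_*}{r^{C}\epsilon^{m+3}}.\tag{15}$$

To see this, apply Duhamel's formula to $\rho_{m+3}$ between $t$ and $t'=(1+h)t$, and evaluate it at $(y,y,y,x)$:

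$$\frac{\Gamma_m(t')}\lambda=P_{ht}\rho_{m+3}(t)-\sum_jj!\,c_j\sum_{|I|=j}\int_0^{ht}P_\sigma\,\delta_I\Gamma_{m+3-j}(t'-\sigma)\,d\sigma .$$

We estimate the terms with eq. (13).

- Those with $j=1$ are $O(h\bar n^{m+3})$.
- For $j=2$ we have $P_\sigma\delta_I\le C\sigma^{-1/2}$, so these terms are $O(\sqrt h\,\bar n^{m+3})$.
- If $j=3$ and $I$ contains a spectator $x_i$, then $\int dx_i\,P_\sigma\delta_I\le C\sigma^{-1/2}$. After pairing with $F$, these terms also fit in the error of eq. (15).

There remains the term in which $I$ is the triple at $y$. Its kernel has mass $Q_\sigma\le C/\sigma$, and the first absolute moment of its spatial displacements is at most $C\sigma^{-1/2}$. Moving these displacements, and the time shifts of size $ht$, onto $F$ costs no more than the stated error. This leaves $6\Gamma_m(t)\int_0^{ht}Q_\sigma d\sigma$, which combines with $\Gamma_m/\lambda$ through eq. (7) to give eq. (15).

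The same proof gives eq. (15) in every $L^p$ for moments conditioned on $\mathcal F_s$, provided $s\le(1-\epsilon)t$ on the support of $F$.

## IV. Concentration of the Density

In this section $h=\epsilon^{1/2}$ and $u_t=P_{ht}\mu_t/\bar n_t$, so $u\prec1$. Our goal is to show that, for some $\theta>0$,

$$u_t(x)-1\prec\epsilon^\theta.\tag{16}$$

The main difficulty is to exclude large, nearly empty regions.

### A. Rate equation

Let $W$ solve $\partial_tW=\Delta W+(W-u^3)/2t$ with $W_s=u_s$. We claim that, for some $\theta_0>0$,

$$e\equiv u_t-W_t\prec\epsilon^{\theta_0}\qquad(s\le t\le2s).\tag{17}$$

Take $s=1$ and $x=0$, and write $\nu=\bar nu$. Then

$$\bar n_tW_t=P_{t-1}\nu_1-c_1g\int_1^tP_{t-t'}\nu_{t'}^3\,dt'.$$

Let $\varphi(t',z)=p_{t-t'+ht}(z)$, and let $\mathcal N$ count removed particles. The dynamics gives

$$\nu_t(0)=P_{(1+h)(t-1)}\nu_1(0)-\int\varphi\,d\mathcal N+\mathcal M,$$

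where $\mathcal M$ is the martingale of the hops. Burkholder's inequality and eq. (12) give $\mathcal M\prec\epsilon^{-1/2}h^{-1/4}$. The time shifts by $O(h)$ in the kernels cost $O_\prec(h/\epsilon)$, because $\|\partial_\sigma p_\sigma\|_1\le C/\sigma$. It remains to bound $\int\varphi\,(d\mathcal N-c_1g\nu^3dz\,dt')$.

Split this integral with tent functions in time of half-width $\omega\gg h$, leaving out $O(\omega)$-neighborhoods of the endpoints. By eq. (14) with $\vartheta=h$, each piece $X_k$ and each endpoint contribution is $O_\prec(\omega/\epsilon)$.

Condition $X_k$ on the history up to a time $\omega$ before its support. Then $d\mathcal N$ has mean $c_1\Gamma_0\,dz\,dt'$, and $\nu^3$ has mean $P_{ht'}\rho_3+O_\prec(\epsilon^{-2}h^{-1/2})$. By eq. (15), the conditional mean of $X_k$ is $O_\prec(\epsilon^{-3/4}\omega^{-C})$.

After centering, the $X_k$ form three interlaced sequences of martingale differences. Hence

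$$\sum_kX_k\prec\epsilon^{-1}(\sqrt\omega+\epsilon^{1/4}\omega^{-C}).$$

Taking $\omega$ to be a small power of $\epsilon$ proves eq. (17).

Now let $U(t)=(1+\text{const}/t)^{-1/2}$ be a solution of $2t\dot U=U-U^3$, with $\kappa\le U\le1/\kappa$. Direct substitution shows that

$$\Big(\partial_t-\Delta+\frac{u(u+U)}{2t}\Big)\Big(\frac WU-1\Big)=-\frac{e\,(u^2+uU+U^2)}{2tU}.$$

The potential on the left is nonnegative. Apply the Feynman–Kac formula on $O(\ln\epsilon^{-1})$ successive doublings of time. For any $s<t$ in the window, the positive and negative parts then satisfy

$$(u_t/U_t-1)_\pm\le P_{t-s}(u_s/U_s-1)_\pm+O_\prec(\epsilon^{\theta_0}/\kappa).\tag{18}$$

### B. Range of dependence

Let $R=\epsilon^{-7}$, and let $J$ be an interval of length $4R$ or $5R$. Join its ends into a ring and run the process there, using the walks and clocks of the particles that start in $J$. Processes on disjoint rings are independent. We claim that whp the ring and the line agree at time 1, at all points of $J$ farther than $R$ from its ends.

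For the proof we return to lattice units. Cut each interval $[s,2s]$, $s=1,2,4,\dots$, into steps of length $\epsilon^4s$, and treat $[0,1]$ like $[1,2]$. By eq. (10), the probability that $k$ given bonds are crossed in one step by $k$ distinct living particles is at most $(C_k\epsilon)^k$. If the bonds are spaced by $\sqrt s/\epsilon$, the probability that one particle crosses two of them is negligible.

Since $k$ is arbitrary, a given stretch of length $\sqrt s/\epsilon^2$ whp contains a bond that no living particle of either process crosses. If the processes agree between two such bonds at the start of the step, they agree there at its end. There are $O(\epsilon^{-6})$ steps, and the interval of agreement shrinks by $O(\epsilon^{-6}\sqrt T)$ in total. This proves the claim, which has two consequences.

(a) *At time 1, the interval $[-R,R]$ is occupied with probability at least $c>0$.* Indeed, a ring stays occupied forever with probability bounded below. If $q_0=1$, this happens whenever the initial particle number is not divisible by three. If $q_0<1$, the last reaction leaves a survivor with probability at least $1-q_0$. Rotation invariance of the ring gives (a).

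(b) *Let $Y(x)\in[0,1]$ be a translation-covariant function of the particles within $R$ of $x$ at time 1. Its average over an interval of length $\epsilon^{-9}$ is $\mathbb EY+O_\prec(\epsilon)$.* To see this, cut the interval into blocks of length $R$. These form five interlaced families, each equal whp to a family of independent variables. Apply Hoeffding's inequality.

### C. Lower bound

Fix a small $\gamma>0$ and let $K=\lceil\epsilon^{-1+\gamma}\rceil$. We show that

$$\mathbb P\big(\mu_1[-\epsilon^{-\gamma},\epsilon^{-\gamma}]\ge K/2\big)\to1.\tag{19}$$

By (a) and (b), scaled to the time $t_0=\epsilon^{18}$, the interval $I_0=[-2,2]$ whp contains at least $c\epsilon^{-2}>K$ particles at that time.

Proceed to time 1 by steps $t_{k+1}=(1+\vartheta)t_k$ with $\vartheta\asymp\epsilon^\gamma$. Put $l_k=\epsilon^{-\gamma/8}\sqrt{\vartheta t_k}$, and obtain $I_{k+1}$ by extending $I_k$ by $3l_k$ on each side. All these intervals lie well inside $[-\epsilon^{-\gamma},\epsilon^{-\gamma}]$. Whp, no particle visiting this region moves farther than $l_k$ in step $k$. We follow $Y_k=\min(\mu_{t_k}(I_k),K)$ and distinguish two cases.

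Suppose first that some point of $I_k$ has more than $2K$ particles within distance $2l_k$. These particles stay within $3l_k$ of that point. By eq. (14), the number of deaths there is $O_\prec(\epsilon^{-1+11\gamma/8})$, which is whp less than $K$. Hence $Y_{k+1}=K$.

Otherwise, select $Y_k$ particles in $I_k$. Each can react only with two of at most $2K$ neighbors. By eq. (13), except with probability $\epsilon^2$, no two particles in the region are closer than $\epsilon^C$ at time $t_k$, for a suitable fixed $C$. For three particles separated by at least $l$ we have $Q_\sigma(x)\le C\min(\sigma^{-1},l^{-2})$. Equation (9) then bounds the hit probability of each triple by $C\epsilon^2\ln\epsilon^{-1}$.

Combining the two cases,

$$\mathbb EY_{k+1}\ge\mathbb EY_k-CK\epsilon^{2\gamma}\ln\epsilon^{-1}.$$

There are $O(\epsilon^{-\gamma}\ln\epsilon^{-1})$ steps. The final $Y_k$ thus has mean $K(1-o(1))$, which proves eq. (19).

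### D. Concentration

Take $\gamma=\theta_0/6$ and $\kappa=\epsilon^{3\gamma}$, decreasing $\theta_0$ if necessary. Apply (b) to translates of the event in eq. (19). With $\sigma=\epsilon^{-18}$, this gives $P_\sigma u_1\ge c\epsilon^{2\gamma}$ whp. Because $u\prec1$, it follows that $P_\sigma\min(u_1,1)\ge3\kappa$ whp.

Use eq. (18) with $U\equiv1$, for which the error is $O_\prec(\epsilon^{\theta_0})$. It yields $u_{1+\sigma}(x)\ge2\kappa$ whp. By scaling, $\kappa\le u_s(x)\le1/\kappa$ whp at every given point of the window.

Now apply eq. (18) from $s=\epsilon\kappa^2t$. Use $U_s=\kappa$ for the negative part and $U_s=1/\kappa$ for the positive part. In both cases the initial term is negligible and $U_t=1+O(\epsilon)$. This proves eq. (16) with $\theta=\theta_0/2$. We may assume $\theta\le3/8$.

## V. Expansion to All Orders

### A. Centered moments

Define

$$v_m(x)=\sum_{I}(-1)^{m-|I|}\frac{\rho_{|I|}((x_i)_{i\in I})}{\bar n^{|I|}},\qquad w_m(y,x)=\sum_{I}(-1)^{m-|I|}\frac{\Gamma_{|I|}(y,(x_i)_{i\in I})}{g\bar n^{|I|+3}},$$

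where $I$ runs over the subsets of $\{1,\dots,m\}$. These functions are bounded by eq. (13), and $v_0=1$. Define $S_m$ by

$$w_m(y,x)=v_m(x)+3v_{m+1}(y,x)+S_m(y,x).\tag{20}$$

The hierarchy (6) becomes

$$\Big(\partial_t-\Delta+\frac mt\Big)v_m=-\frac1{2t}\sum_iS_{m-1}-\frac\xi{\sqrt t}\sum_{|I|=2}\delta_Iw_{m-2}-4\sqrt3\pi\epsilon^2\sum_{|I|=3}\delta_Iw_{m-3},\tag{21}$$

with arguments as in eq. (6). The contact relation (15) becomes

$$S_m\simeq3(P_{ht}v_{m+2})(y,y,x)+(P_{ht}v_{m+3})(y,y,y,x)-\epsilon^2\ln(ht)\,w_m.\tag{22}$$

Here $\simeq$ means equality after pairing with $F$, with error $O(\sqrt h\,r^{-C}\|F\|_*)$. The model now enters only through $\xi$ and $\epsilon$.

Concentration gives, for the particular choice $h=\epsilon^{1/2}$,

$$P_{ht}v_m\prec\epsilon^{\theta m}.\tag{23}$$

Indeed, put $\varphi_i=p_{ht}(\cdot-x_i)/\bar n$. Inclusion–exclusion expresses $P_{ht}v_m$ as the expectation of a sum over partitions of $\{1,\dots,m\}$. A singleton contributes the factor $u(x_i)-1\prec\epsilon^\theta$. A larger block $I$ contributes a constant times $\mu_t(\prod_{i\in I}\varphi_i)\prec\epsilon^{3(|I|-1)/4}\le\epsilon^{\theta|I|}$. Hölder's inequality gives eq. (23).

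### B. Substitution rules

Call an $\epsilon$-dependent test function *admissible* if it is smooth in continuous variables, is supported in $\epsilon^C\le t\le2$, and has each Schwartz seminorm bounded by a power of $1/\epsilon$. Let $\|F\|$ be its space-time $L^1$ norm. Since $T=\tau e^{1/\epsilon^2}$, replacing lattice sums, Laplacians and heat kernels by their continuum versions on such functions causes negligible errors.

Fix $N$. Each of eqs. (20)–(22) rewrites one pairing as a finite sum of pairings with new admissible test functions, up to an error $O(\epsilon^N)$.

- Equation (20) rewrites $\langle F,w_m\rangle$, after integrating out $y$ where necessary.
- Equation (22) rewrites $\langle F,S_m\rangle$, with $h$ a sufficiently high power of $\epsilon$ and $P_{ht}$ moved onto $F$.
- For $m\ge1$, eq. (21) rewrites $\langle F,v_m\rangle$. We pair it with
$$\tilde F(s)=\int_s^\infty(s/t)^mP_{t-s}F(t)\,dt,$$
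cut off smoothly below a time $s_0$. The cutoff costs $O(s_0\epsilon^{-C}\|F\|)$, so we take $s_0$ to be a high power of $\epsilon$.

With the factors $\xi$ and $\epsilon^2$ displayed separately, every new test function has norm at most

$$C\ln(\epsilon^{-1})\,\|F\|+O(\epsilon^N).\tag{24}$$

This is immediate for the first two rules. For the third, $\|\tilde F/s\|\le\|F\|/m$. Restricting $P_\sigma F$ to a double or a triple diagonal multiplies the spatial $L^1$ bound by $C\sigma^{-1/2}$ or $C\sigma^{-1}$, respectively. The first factor is integrable. We use the second only for $\sigma\ge\epsilon^{C'}$, since admissibility makes the remaining range contribute $O(\epsilon^{C'-C})$.

### C. Termination

Let $\alpha_m$ be the supremum of the $\alpha$ such that

$$\langle F,v_j\rangle=O(\epsilon^\alpha\|F\|+\epsilon^N)$$

for all $j\ge m$, all $N$ and all admissible $F$. Clearly $\alpha_0\ge0$. By eqs. (20) and (22), the same exponent serves for $w_j$ and $S_j$ with $j\ge m$.

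Apply Duhamel's formula to eq. (21) over the short interval from $t$ to $(1+\epsilon^{1/2})t$. The initial term is bounded by eq. (23). By the kernel estimates just used, the three source terms gain factors $\epsilon^{1/2}$, $\xi\epsilon^{1/4}$ and $\epsilon^2\ln\epsilon^{-1}$. Thus

$$\alpha_m\ge\min(\theta m,\ \alpha_{m-3}+\tfrac12),\qquad\text{so that}\quad\alpha_m\to\infty.\tag{25}$$

The density is $\bar n_1(1+v_1(1))$. Equation (21) with $m=1$ reads $\partial_t(tv_1)=-S_0/2$. Since $v_1$ and $S_0$ are bounded and independent of position,

$$v_1(1)=\langle F,S_0\rangle+O(\epsilon^N)$$

for an admissible $F$ of bounded norm. We take a smoothed version of $-\frac12\mathbf 1_{[\epsilon^N,1]}(t)$ times a fixed spatial bump of integral one.

Now apply the three rules repeatedly, stopping a term when it reaches $v_0=1$. Assign the degrees $2m$, $2m-1$ and $2m+3$ to $v_m$, $w_m$ and $S_m$, respectively. Assign degree 6 to each factor of $\xi$ or $\epsilon$. Inspection shows that every substitution strictly raises the degree.

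After sufficiently many rounds, each unstopped term therefore has either a high power of $\epsilon$ or a large index $m$. By eqs. (24) and (25), all these terms are $O(\epsilon^N)$. The number of rounds depends only on $N$.

### D. Universality

Choose all cutoffs and smoothing scales above to be fixed powers of one parameter $r$, with exponents increasing sufficiently fast from round to round. The estimates are then uniform for $\epsilon^4\le r\le\epsilon$, and give

$$1+v_1(1)=\sum_{j,k}f_{jk}(r)\,\xi^j\epsilon^{2k}+O(\epsilon^N).\tag{26}$$

The sum is finite. Its coefficients are integrals of continuum heat kernels and cutoff functions, so they contain no model parameter. By eq. (24), they grow at most as powers of $\ln r^{-1}$.

The cutoffs can be removed without analyzing individual diagrams, because the left side of eq. (26) does not depend on $r$. For $r^2\le r'\le r$ and $r\le\epsilon\le2r$, subtraction gives

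$$\sum_{j,k}[f_{jk}(r)-f_{jk}(r')]\,\xi^j\epsilon^{2k}=O(r^N).$$

Varying $T$ makes $\epsilon/r$ range over $[1,2]$. Varying the $q_\ell$ gives infinitely many values of $\xi/\epsilon$. Polynomial interpolation at finitely many of these values yields

$$|f_{jk}(r)-f_{jk}(r')|\le Cr^{N-j-2k}.$$

For $j+2k<N$, sum this bound along $r,r^2,r^4,\dots$. It follows that $f_{jk}(r)=f_{jk}+O(r^{N-j-2k})$ for some number $f_{jk}$.

Setting $r=\epsilon$ in eq. (26) gives eq. (3), with an extra power of $\ln L$ in the error. Using $N+1$ in place of $N$ removes that factor. Uniqueness of asymptotic expansions shows that the $f_{jk}$ do not depend on $N$. This proves eq. (3).

## VI. Two-Loop Coefficients

To find the first coefficients, it suffices to solve eqs. (20)–(22) in the continuum through order $\epsilon^2$, with $v_0=1$ and $v_m=0$ for $m\ge5$. Applying the same substitutions to this approximate solution produces the same stopped terms. It therefore gives $v_1(1)$ up to $O_\prec(\epsilon^3)$.

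Write $v_m$ in terms of connected parts $G_1,G_2=O(\epsilon)$ and $G_3=O(\epsilon^2)$. To this order $v_4$ is the sum of the three pairings $G_2G_2$, which solves its equation by the product rule. The remaining equations are

$$-2\,\partial_t(tG_1)=S_0=3G_1^2+3(1+G_1)G_2(0)+P_{ht}G_3(0,0,0)-\epsilon^2\ln ht,$$

$$\Big(\partial_t-\Delta+\frac2t\Big)G_2=-\frac{[6G_1+3G_2(0)]G_2+3G_3(x_1,x_1,x_2)}t-\frac{\xi\,[1+3G_1+3G_2(0)]}{\sqrt t}\,\delta_{12},$$

$$\Big(\partial_t-\Delta+\frac3t\Big)G_3=-\frac3t\sum_iG_2(x_{ij})G_2(x_{ik})-\frac{3\xi}{\sqrt t}\sum_{i<j}\delta_{ij}G_2(x_{ik})-4\sqrt3\pi\epsilon^2\delta_{123}.$$

Here $x_{ij}=x_i-x_j$ and $\{i,j,k\}=\{1,2,3\}$.

The solutions below are Hölder continuous in space, apart from a logarithmic singularity of $G_3$ at the triple diagonal. Against admissible test functions, dropping $P_{ht}$ costs a positive power of $h$ everywhere except in $G_3(0,0,0)$, where we have kept it. The $G_2$ and $G_3$ found below depend only on $x/\sqrt t$, so we give their Fourier transforms at $t=1$.

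At first order,

$$\hat G_2=-\xi\,\Omega(p),\qquad\Omega(p)=\int_0^1u^{3/2}e^{-2p^2(1-u)}du .$$

Thus $G_2(0)=-3\sqrt{2\pi}\,\xi/32$ and $G_1=-\frac32G_2(0)=b\xi$, where $b=f_{10}=9\sqrt{2\pi}/64$. This agrees with [3,5].

With $p_1+p_2+p_3=0$, the three-point function is

$$\hat G_3=\int_0^1du\,u^3e^{-(1-u)\sum p_i^2}\big[3\xi^2\Phi(\sqrt u\,p)-4\sqrt3\pi\epsilon^2\big],$$

$$\Phi(p)=\sum_i\Omega(p_i)-\sum_{i<j}\Omega(p_i)\Omega(p_j).$$

Its $\epsilon^2$ part contributes

$$-\epsilon^2\int_0^1\frac{u^3du}{1-u+h}=\epsilon^2\Big(\ln h+\frac{11}6\Big)+O(\epsilon^2h\ln h^{-1})$$

to $P_{ht}G_3(0,0,0)$. The $\ln h$ cancels in $S_0$, as it must.

A source $-t^{-1}\Sigma(x/\sqrt t)$ in the equation for $G_2$ adds $-\int\frac{dp}{2\pi}\hat\Sigma(p)H(p)$ to $G_2(0)$, where

$$H(p)=\int_0^1s\,e^{-2p^2(1-s)/s}ds.$$

We need the integral

$$\int\frac{dp}{2\pi}\,\Omega H=\frac1{\sqrt{8\pi}}\int_0^1\frac{w^{3/2}\ln(1/w)}{\sqrt{1-w}}\,dw=\frac{2b}3\Big(2\ln2-\frac76\Big).$$

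Since $6G_1+3G_2(0)=4b\xi$ and $3G_1+3G_2(0)=b\xi$ at first order, the second-order part of $3G_2(0)$ is

$$b^2\xi^2\Big(16\ln2-\frac{34}3\Big)-9\int\frac{dp_1dp_2}{(2\pi)^2}\,\hat G_3\,H(p_3).$$

Also $3G_1^2+3G_1G_2(0)=b^2\xi^2$. Altogether, the second-order part of $S_0$ is

$$\xi^2\Big[b^2\Big(16\ln2-\frac{31}3\Big)+3\mathcal I\Big]+\epsilon^2\Big[\frac{11}6+9\mathcal J-\ln t\Big],\tag{27}$$

where

$$\mathcal I=\int\frac{dp_1dp_2}{(2\pi)^2}\,[1-9H(p_3)]\int_0^1du\,u^3e^{-(1-u)\sum p_i^2}\,\Phi(\sqrt u\,p),\tag{28}$$

$$\mathcal J=\sqrt3\int_0^1\frac{dy}{y^2}\int_0^y\frac{x^3\,dx}{\sqrt{(y-x)(4-y-3x)}}.$$

The integral (28) converges absolutely because $\Omega(p)\le C/(1+p^2)$. To obtain $\mathcal J$ we did the Gaussian momentum integrals and set $x=us$, $y=s$.

The integral $\mathcal J$ can be evaluated in closed form. Let $\cosh\chi=(2+y)/(2-2y)$ and $\zeta=\sqrt{y(4-y)/3}$. The $x$ integration gives

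$$\mathcal J=\int_0^1\frac{dy}{y^2}\Big[\frac{20-6y+6y^2+7y^3}{27}\,\chi-\frac{20+4y+9y^2}{18}\,\zeta\Big].$$

Substitute $y=2-2\cos\phi$, for which $d\chi=\sqrt3\,d\phi/(1-y)$, and integrate by parts. The divergences at $y=0$ cancel between the two terms, and the finite parts are as follows.

| $k$ | $-2$ | $-1$ | $0$ | $1$ |
|---|---|---|---|---|
| $\int_0^1 y^k\chi\,dy$ | $-\frac32$ | $\frac{4\pi^2}9$ | $\frac\pi{\sqrt3}$ | $\frac{\sqrt3\pi-3}2$ |
| $\int_0^1 y^k\zeta\,dy$ | $-2-\frac\pi{3\sqrt3}$ | $1+\frac{2\pi}{3\sqrt3}$ | $-\frac12+\frac{2\pi}{3\sqrt3}$ | not needed |

For the entry $4\pi^2/9$, put $z=\tanh(\chi/2)$, so that $y=4z^2/(3+z^2)$. Then use

$$\int_0^1\frac{dz}{1-z^2}\ln\frac{a^2+z^2}{a^2+1}=-\arctan^2\frac1a$$

at $a=0$ and $a=\sqrt3$. This identity follows by differentiating in $a$. Summing the entries gives

$$\mathcal J=\frac34+\frac{\sqrt3\,\pi}6-\frac{8\pi^2}{81}.$$

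Finally, $G_1(1)=-\frac12\int_0^1S_0\,dt$. Equation (27) then gives $f_{01}=-\frac12(\frac{17}6+9\mathcal J)$ and $f_{20}=-\frac12[b^2(16\ln2-\frac{31}3)+3\mathcal I]$, which are the values in eq. (4).

## VII. Summary

For three-particle reactions on the line, the density has an asymptotic series to all orders in $1/\sqrt{\ln(t/\tau)}$ with universal coefficients, as the RG argument of [5] anticipated. The initial density drops out of every order, and the reaction rate appears only in $\tau$. Since $\tau$ is independent of the reaction products, the field rescaling relations carry no logarithmic transient.

The first correction beyond eq. (1) is now determined by eq. (5). Its part $f_{01}\approx-4.49$ acts as a shift of $L$ by about $-9$. This is substantial next to $\ln10^8\approx18$, the logarithm of the longest time simulated in [5].

We have left $\mathcal I$ as an explicit integral, and we make no claim that the series converges. The proof covers continuous-time hopping at finite rates. Extending it to the synchronous dynamics with instantaneous reactions used in [5] would permit a direct comparison with those data.
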